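\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{prop}[equation]{Proposition}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{defns}[equation]{Definitions}
\newtheorem{rem}[equation]{Remark}
\newtheorem{exa}[equation]{Example}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\cc}{\operatorname{cc}}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\hs}[1]{\|#1\|_{\mathrm{HS}}}
\newcommand{\op}[1]{\|#1\|_{\mathrm{op}}}
\newcommand{\ep}{\varepsilon}
\newcommand{\sands}{\quad\text{and}\quad}

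\begin{document}

\title[The vector in subspace problem]
{On the classical communication cost of\\ the vector in subspace problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
How many bits must two parties exchange to decide whether a unit vector
in $\bR^n$, known to the first, lies in a subspace known to the second
or in its orthogonal complement? The question dates from the 1990s. One
message of $\log_2n$ qubits is enough, but the classical cost has only
been known to lie between the orders $n^{1/3}$ and $n^{1/2}$. We show
that $n^{1/2}$ is correct, however many rounds are allowed, and find the
cost of the approximate problem for real, complex and quaternionic
subspaces of every dimension. We also prove the conjecture on sampling
the sphere by a subspace and its complement that Grupel presented as a
route to this bound. The two kinds of input are joined by a ladder of
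invariant measures, and L\"owdin's symmetric orthogonalisation realises
each rung by independent Gaussian frames. An inequality for Wishart
matrices then becomes a second order recurrence, which says that the
measure of a product set is almost log-convex along the ladder. It
follows that the worst case classical cost of replacing a one-way
protocol with $q$ qubits has order exactly $2^{q/2}$.
\end{abstract}

\maketitle

\section{Introduction}\label{in}

Communication complexity was introduced by Yao in 1979 \cite{yao:scq},
and acquired a quantum counterpart in 1993 \cite{yao:qcc}. Soon
afterwards, Kremer \cite{kre:qc} isolated a geometrical problem that
captures the power of a single quantum message. In 1999, Raz
\cite{raz:esq} used a variant requiring two messages to give the first
exponential separation of quantum from classical communication with
bounded error. Separations between the one-way models followed
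\cite{bjk:esq,gkkrw:eso}, and in 2011 Klartag and Regev \cite{klre:qow}
proved that Kremer's problem itself is exponentially harder for
classical players, even when they interact freely. Their lower bound did
not meet the known upper bound. The gap has since been studied as a
question on concentration of measure \cite{gru:sos}, and is related to
the compression of quantum states \cite{gosm:ccd}.

Let $\bK$ denote $\bR$, $\bC$ or $\bH$. Alice is given a unit vector $x$
in $\bK^n$, and Bob a subspace $H$ of dimension $m$, with orthogonal
projection $P_H$. Their \emph{overlap} is
\[
t(x,H)\;=\;|P_Hx|^2\,.
\]
They are promised that $t\geq 1/2+\ep$ or $t\leq 1/2-\ep$, and must
decide which. A \emph{protocol} may use public random coins and any
number of rounds, and its transcript determines the answer. Messages are
Borel functions of the inputs and coins. We write $\cc_\bK(n,m,\ep)$ for
the least $L$ such that some protocol always exchanges at most $L$ bits,
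and is correct with probability at least $2/3$ on every input that
satisfies the promise. Passing to $H^\perp$ allows us to assume that
$m\leq n/2$. Throughout, $c$ and $C$ denote positive absolute constants,
whose values may change from one occurrence to the next.

The \emph{vector in subspace problem} is the case $m=n/2$ and $\ep=1/2$,
in which $x$ lies in $H$ or in $H^\perp$. It is solved without error if
Alice sends $x$ as a state of $\lceil\log_2n\rceil$ qubits, for Bob to
measure. Classically, the bounds
\begin{equation}\label{known}
c\,n^{1/3}\;\leq\;\cc_\bR(n,n/2,1/2)\;\leq\;C\,n^{1/2}
\end{equation}
are due to Klartag and Regev, and to Raz, respectively. Whether the
upper bound is sharp is left open in \cite{klre:qow}, and we know of no
later improvement to \eqref{known} for general protocols. Our main
result, proved in \S\ref{co}, closes the gap.

\begin{thm}\label{main}
For any $1\leq m\leq n/2$ and $1/(2\sqrt m)\leq\ep\leq 1/2$,
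\[
c\,\sqrt m/\ep\;\leq\;\cc_\bK(n,m,\ep)\;\leq\;C\sqrt m/\ep\,.
\]
In particular, the vector in subspace problem has classical cost
$\Theta(\sqrt n)$.
\end{thm}

The new content is the lower bound. Corollary \ref{qubits} deduces that
a one-way protocol with $q$ qubits can always be replaced by
$O(2^{q/2})$ bits of classical conversation, and that this order is
sometimes necessary.

Several partial results were available. For one-way classical protocols,
the order $\sqrt n$ comes from hidden matching problems; see
\cite{gkkrw:eso,gosm:ccd}. Grupel \cite{gru:sos} obtained it for two-way
protocols of bounded total rank. Montanaro \cite{mon:qsc} proved a
linear lower bound for the harder task of sampling from a measurement
with many outcomes. Larger separations are known when the quantum
players may themselves interact \cite{basi:kfo,ssw:osr}, but these do
not bound the cost of simulating a single message.

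The exponent $1/3$ has a geometrical origin. Let $\sigma$ and $\sigma_H$
be the uniform probability measures on the unit spheres of $\bR^n$ and
$H$, and write $\sigma_H(A)$ for $\sigma_H(A\cap H)$. Klartag and Regev
show that $\sigma_H(A)$ is close to $\sigma(A)$, except for a proportion
$Ce^{-cn^{1/3}}$ of half dimensional subspaces, whenever
$\sigma(A)\geq Ce^{-cn^{1/3}}$. Spherical caps prevent any improvement
of this exponent. However, a subspace that sees too little of a cap has
a complement that sees too much. The conjecture presented in
\cite{gru:sos} is that this compensation always occurs: if
$\sigma(A)\geq e^{-c\sqrt n}$, then
$(\sigma_H(A)\,\sigma_{H^\perp}(A))^{1/2}\geq 0.9\,\sigma(A)$, except
for a proportion $e^{-c\sqrt n}$ of subspaces. It is proved there for
sets that depend on $O(\sqrt n)$ directions. We prove it for all sets
and all large $n$, as the case $s=c\sqrt n$ of the following.

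\begin{thm}\label{sampling}
Let $n$ be even, let $\log n\leq s\leq c\sqrt n$, and let
$A\subset S^{n-1}$ be a Borel set with $\sigma(A)\geq e^{-s}$. Then a
uniformly random subspace $H$ of dimension $n/2$ satisfies
\[
\sigma_H(A)\,\sigma_{H^\perp}(A)\;\geq\;(1-Cs^2\!/n)\,\sigma(A)^2
\]
with probability at least $1-e^{-s}$.
\end{thm}

Both theorems rest on a single inequality for product sets, Proposition
\ref{recur}. It compares the measures of such a set at three
neighbouring values of the overlap, after suitable averaging. The first
difference may be large, which is what stops earlier arguments at
$n^{1/3}$. We show that its square is dominated by the second
difference, up to a small error. Second differences sum to zero over the
possible transcripts of a protocol, so the large first differences must
be rare.

The orthogonalisation step is taken from Boote and Ray's study of the
symmetric squares of projective spaces \cite{bora:ssc}. They use the
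overlap of two lines as a coordinate that runs from the diagonal to the
space of orthogonal pairs. They then apply L\"owdin's process
\cite{low:npc} to split an arbitrary frame, equivariantly, into an
orthonormal frame and its Gram matrix. We use a similar coordinate for a
line and a subspace, and the same splitting to replace Bob's subspace by
a frame of independent Gaussian vectors.

On the analytic side, we are indebted to work on the Gap-Hamming
problem. Chakrabarti and Regev \cite{chre:olb} balance two opposite
correlations against each other, and Vidick \cite{vid:cio} and Sherstov
\cite{she:ccg} argue that an inner product cannot concentrate on a large
product set. Hadar, Liu, Polyanskiy and Shayevitz \cite{hlps:cce} use
public randomness to transport an estimate at independence to other
values of a correlation. Girish, Sinha, Tal and Wu \cite{gstw:fgc} bound
the correlation of protocols with bilinear and biquadratic forms; the
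case $k=1$ of \eqref{tvstep} below has the same exponent $3/2$ as their
biquadratic bound. The estimate of \S\ref{hyse} is essentially that of
\cite{klre:qow}.

The argument is divided as follows, and some special cases are tabulated
in an Appendix.
\begin{enumerate}
\item[\ref{ovor}.] Overlaps and orthogonalisation
\item[\ref{wimo}.] Wishart moments
\item[\ref{gare}.] Gaussian rectangles
\item[\ref{hyse}.] Hyperplane sections
\item[\ref{re}.] The recurrence
\item[\ref{sa}.] Sampling
\item[\ref{co}.] Communication.
\end{enumerate}

\section{Overlaps and orthogonalisation}\label{ovor}

This section joins the two kinds of input by a sequence of invariant
measures, and gives a Gaussian model for each. Until Theorem \ref{main}
is deduced in \S\ref{co}, the scalars are real and $n=2m\geq 4$. All
sets and functions are Borel.

Let $Gr$ be the Grassmannian of $m$-planes in $\bR^n$, with invariant
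probability measure $\mu$, and put $\nu=\sigma\times\mu$. A
\emph{rectangle} is a subset $A\times B$ of $S^{n-1}\times Gr$.

If $(x,H)$ has overlap $t$, then $x=\sqrt t\,e+\sqrt{1-t}\,f$ for unit
vectors $e$ in $H$ and $f$ in $H^\perp$. So $O(n)$ acts transitively on
the pairs of overlap $t$. Let $\nu_t$ be the invariant probability
measure on this orbit; it is the law of $(Ux,UH)$ for a Haar random $U$
in $O(n)$. The two extreme orbits satisfy
\begin{equation}\label{ends}
\nu_1(A\times B)=\int_B\sigma_H(A)\,d\mu\sands
\nu_0(A\times B)=\int_B\sigma_{H^\perp}(A)\,d\mu\,.
\end{equation}

\begin{defns}
For any integer $k\geq 1$, let $\beta_k$ be the probability measure on
$[0,1]$ with density proportional to $t^{m/2-1}(1-t)^{k/2-1}$, and let
$\beta_0$ be the point mass at $1$. The \emph{ladder} consists of the
measures
\[
\lambda_k\;=\;\int_0^1\nu_t\,d\beta_k(t)\,.
\]
The \emph{mirror image} of $R\subset S^{n-1}\times Gr$ is
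$R'=\{(x,H^\perp):(x,H)\in R\}$.
\end{defns}

Thus $\beta_k$ is the law of the overlap of an $m$-plane in $\bR^{m+k}$
with a uniform unit vector of that space. In particular,
$\lambda_0=\nu_1$ and $\lambda_m=\nu$. Mirror images of rectangles are
rectangles, and $\nu_t(R')=\nu_{1-t}(R)$.

Write $N=m+k$ and $u=1-t$. For $k\geq 1$, evaluation of beta integrals
gives
\begin{equation}\label{shift}
u\,d\beta_k\;=\;\frac kN\,d\beta_{k+2}\sands
u^2\,d\beta_k\;=\;\frac{k(k+2)}{N(N+2)}\,d\beta_{k+4}\,.
\end{equation}
Since $\beta_m$ is invariant under $t\mapsto 1-t$, and
$d\beta_{m+2}=2u\,d\beta_m$, it follows that
\begin{equation}\label{mirror}
\lambda_m(R')=\lambda_m(R)\sands
\lambda_{m+2}(R)+\lambda_{m+2}(R')=2\lambda_m(R)\,.
\end{equation}

Now fix $1\leq k\leq m$, so that $\bR^N\subset\bR^n$. Let $x$ be a
vector in $\bR^N$ and $G$ an $N\times k$ matrix, all of whose entries
are independent standard normal variables, and put $\hat x=x/|x|$.
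Almost surely, $G$ has rank $k$. L\"owdin's orthogonalisation is the
factorisation
\[
G\;=\;Y\Sigma^{1/2},\qquad\text{where}\quad\Sigma=G^{\top}G\sands
Y=G\Sigma^{-1/2}.
\]
The columns of $Y$ are orthonormal, and $P=YY^\top$ is the projection
onto the column space of $G$. For two unit columns, this is the real
form of the splitting used in \cite[\S3]{bora:ssc}.

\begin{lem}\label{lowdin}
For any $v$ in $\bR^N$,
\[
\bE\big[\,|G^\top v|^2\bigm|P\,\big]=N|Pv|^2\sands
\bE\big[\,|G^\top v|^4\bigm|P\,\big]=N(N+2)|Pv|^4.
\]
\end{lem}
\begin{proof}
Left multiplication by $O(N)$ preserves the law of $G$, fixes $\Sigma$,
and acts transitively on the frames $Y$. So $Y$ and $\Sigma$ are
independent. Moreover $|G^\top v|^2=e^\top\Sigma e$, where $e=Y^\top v$
has length $|Pv|$. For fixed $e$, the variable $e^\top\Sigma e=|Ge|^2$
is $|e|^2$ times a $\chi^2$ variable with $N$ degrees of freedom, whose
first two moments are $N$ and $N(N+2)$.
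\end{proof}

The $m$-plane $H_G=\ker P\subset\bR^N$ has overlap $t=1-u$ with
$\hat x$, where $u=|P\hat x|^2$, and $t$ has law $\beta_k$. Let $U$ be
Haar random in $O(n)$, and independent of $x$ and $G$. Integrating first
over $U$ shows that
\begin{equation}\label{model}
\bE\big[\,1_R(U\hat x,UH_G)\,F(x,G)\,\big]\;=\;
\bE\big[\,\nu_t(R)\,F(x,G)\,\big]
\end{equation}
for any set $R$ and integrable $F$. In particular, $(U\hat x,UH_G)$ has
law $\lambda_k$.

\begin{rem}\label{product}
The measure $\lambda_k$ is not a product when $k<m$. Nevertheless, for a
rectangle $R$ and \emph{fixed} $U$, the event $(U\hat x,UH_G)\in R$ is a
product set in the independent variables $x$ and $G$.
\end{rem}

\section{Wishart moments}\label{wimo}

Here we introduce two polynomials in $x$ and $G$, which compute first
and second differences along the ladder. We also estimate the moments of
their constituents.

Let $\cS$ be the space of real symmetric $N\times N$ matrices, with
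inner product $\br{Q,Q'}=\tr QQ'$ and norm $|Q|$. Self-adjoint operators
on $\cS$ also carry the trace inner product, with norm $\hs{\cdot}$, and
have operator norm $\op{\cdot}$. They are spanned by the operators
$Q\otimes Q$, which send $Q'$ to $\br{Q,Q'}Q$.

\begin{defns}
Put $\zeta=\zeta(G)=GG^\top-kI$, and let $\Theta=\Theta(G)$ be the
self-adjoint operator on $\cS$ with quadratic form
\begin{equation}\label{theta}
\br{Q,\Theta Q}\;=\;\br{Q,\zeta}^2-2k|Q|^2-4\br{Q^2,\zeta}\,.
\end{equation}
Define $\xi$ and $\Xi$ by the same formulae, with the single column $x$
in place of $G$ and $1$ in place of $k$. Finally, put
\[
Z\;=\;\br{\xi,\zeta}\sands W\;=\;\br{\Xi,\Theta}\,.
\]
\end{defns}

\begin{lem}\label{condexp}
The conditional means of $Z$ and $W$, given $\hat x$ and $P$, are
$N(Nu-k)$ and
\[
N(N+2)\big(N(N+2)u^2-2N(k+2)u+k(k+2)\big)+4N(k+2)(Nu-k)
\]
respectively.
\end{lem}
\begin{proof}
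By Lemma \ref{lowdin}, $\bE[\zeta\mid P]=NP-kI$. This has trace zero, so
$\bE[Z\mid x,P]=N|Px|^2-k|x|^2$. The first formula follows, because
$|x|$ is independent of $\hat x$ and $\bE|x|^2=N$.

For the second, let $\Delta$ be the Laplacian in $x$, and put
$\mathcal{W}=1-\Delta/2+\Delta^2/8$. If $q=x^\top Qx$, then
$\Delta q^2=4q\tr Q+8x^\top Q^2x$ and
$\Delta^2q^2=8(\tr Q)^2+16|Q|^2$. Hence $\mathcal{W}q^2=\br{Q,\Xi Q}$.
By linearity,
\[
\br{\Xi,T}\;=\;\mathcal{W}\br{xx^\top,T(xx^\top)}
\]
for every self-adjoint operator $T$ that does not depend on $x$. Take
$T=\bE[\Theta\mid P]$. Substituting $Q=xx^\top$ in \eqref{theta} gives
\[
|G^\top x|^4-2(k+2)|x|^2|G^\top x|^2+k(k+2)|x|^4,
\]
so Lemma \ref{lowdin} shows that $\bE[W\mid x,P]=\mathcal{W}F$, where
\[
F\;=\;N(N+2)|Px|^4-2N(k+2)|x|^2|Px|^2+k(k+2)|x|^4.
\]
The Laplacians of $|Px|^4$, $|x|^2|Px|^2$ and $|x|^4$ are
\[
4(k+2)|Px|^2,\quad(2N+8)|Px|^2+2k|x|^2,\sands 4(N+2)|x|^2.
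\]
Thus $\Delta F=-8(k+2)(N|Px|^2-k|x|^2)$ and $\Delta^2F=0$. It remains to
average $F-\Delta F/2$ over $|x|$, using $\bE|x|^4=N(N+2)$.
\end{proof}

It is convenient to introduce the weights
\[
w_k\;=\;(m+k)(m+k-2),
\]
so that $w_k=N(N-2)$ and $w_{k+2}=N(N+2)$.

\begin{cor}\label{diffs}
Let $\phi$ be a bounded function on $[0,1]$, and write
$D_j=\int\phi\,d\beta_{j+2}-\int\phi\,d\beta_j$. Then
\[
\bE[\phi(t)Z]=NkD_k\sands
\bE[\phi(t)W]=k(k+2)\big(w_{k+2}D_{k+2}-w_kD_k\big).
\]
\end{cor}
\begin{proof}
Combine Lemma \ref{condexp} with \eqref{shift}. This gives the first
formula directly, and expresses $\bE[\phi(t)W]$ as
$Nk(k+2)\big((N+2)(D_{k+2}-D_k)+4D_k\big)$.
\end{proof}

Write $\|\cdot\|_r$ for the $L^r$ norm, where $r\geq 2$. We need the
moment forms of Bernstein's inequality and of Gaussian concentration
\cite[\S\S2.8, 5.2]{ver:hdp}. They state that a standard Gaussian vector
$z$ in any Euclidean space satisfies
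\begin{equation}\label{bern}
\big\|\textstyle\sum_ia_i(z_i^2-1)\big\|_r\;\leq\;
C\big(\sqrt r\,(\sum_ia_i^2)^{1/2}+r\max_i|a_i|\big)
\end{equation}
for any real $a_i$, and
\begin{equation}\label{conc}
\big\||Tz|\big\|_r\;\leq\;\hs{T}+C\sqrt r\,\op{T}
\end{equation}
for any linear map $T$. In addition,
$\|\br{v,z}\|_r\geq c\sqrt r\,|v|$ for any vector $v$.

\begin{lem}\label{moments}
For any $r\geq 2$, any $Q$ in $\cS$, and any self-adjoint $T$,
\begin{align}
\|\br{Q,\zeta}\|_r&\;\leq\;C\sqrt{r(k+r)}\,|Q|\,,\label{mom1}\\
\|\br{T,\Theta}\|_r&\;\leq\;
C(k+r)\big(\sqrt r\,\hs{T}+r\op{T}\big).\label{mom2}
\end{align}
\end{lem}
\begin{proof}
By rotation invariance we may take $Q$ to be diagonal. Then
$\br{Q,\zeta}=\sum_{a,l}Q_{aa}(G_{al}^2-1)$, and \eqref{mom1} follows
from \eqref{bern}.

Let $z$ be a standard Gaussian vector in $\cS$, independent of $G$.
Conditioning first on $G$ and then on $z$ gives
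\[
c\sqrt r\,\big\||T\zeta|\big\|_r\;\leq\;\|\br{Tz,\zeta}\|_r\;\leq\;
C\sqrt{r(k+r)}\,\big\||Tz|\big\|_r\,,
\]
and therefore, by \eqref{conc},
\begin{equation}\label{vect}
\big\||T\zeta|\big\|_r\;\leq\;
C\sqrt{k+r}\,\big(\hs{T}+\sqrt r\,\op{T}\big).
\end{equation}

Next let $G'$ be an independent copy of $G$, and put
$\zeta_\pm=\zeta((G\pm G')/\sqrt2)$. These are independent copies of
$\zeta$, and
\[
4\br{Q,\zeta_+}\br{Q,\zeta_-}\;=\;
\br{Q,\zeta(G)+\zeta(G')}^2-4\big(\tr G'^{\top}QG\big)^2.
\]
The mean of the right hand side over $G'$ is
$\br{Q,\zeta}^2+2k|Q|^2-4\br{Q^2,GG^\top}$, which equals
$\br{Q,\Theta Q}$. By linearity,
$\br{T,\Theta}=4\,\bE[\br{\zeta_+,T\zeta_-}\mid G]$ for every $T$.
Jensen's inequality, followed by \eqref{mom1} for $\zeta_+$, now gives
\[
\|\br{T,\Theta}\|_r\;\leq\;4\|\br{\zeta_+,T\zeta_-}\|_r\;\leq\;
C\sqrt{r(k+r)}\,\big\||T\zeta_-|\big\|_r\,.
\]
So \eqref{mom2} follows from \eqref{vect}.
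\end{proof}

\section{Gaussian rectangles}\label{gare}

The aim of this section is to show that, on any product set which is not
too small, the mean of $W$ almost dominates the square of the mean of
$Z$. The reason is that conditioning may increase a variance greatly,
but cannot reduce it below zero.

\begin{defn}
A self-adjoint operator $K$ on $\cS$ is \emph{$r$-admissible} if its
eigenvalues are all at least $-1$, and
\[
|\br{K,T}|\;\leq\;\sqrt r\,\hs{T}+r\op{T}
\]
for every self-adjoint $T$.
\end{defn}

\begin{lem}\label{pairing}
Any $r$-admissible operators satisfy $\br{K_1,K_2}\geq-5r$.
\end{lem}
\begin{proof}
Obtain $K'$ from $K_1$ by replacing every eigenvalue greater than $1$ by
$1$, and put $K''=K_1-K'$ and $h=\hs{K'}$. Then $\op{K'}\leq 1$, the
operator $K''$ is positive semidefinite, and $K'K''=K''$. So
\[
h^2+\tr K''\;=\;\br{K_1,K'}\;\leq\;\sqrt r\,h+r\,,
\]
whence $h\leq 2\sqrt r$ and $\tr K''\leq 5r/4$. Admissibility of $K_2$
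gives $\br{K',K_2}\geq-3r$ and $\br{K'',K_2}\geq-\tr K''$. Adding these
completes the proof.
\end{proof}

\begin{lem}\label{onesided}
Let $r\geq 2$, and let bars denote means conditional on an event that is
determined by $G$ and has probability at least $e^{-r}$. Then
\[
|\bar\zeta|^2\;\leq\;Cr(k+r)\sands
\bar\Theta\;=\;\bar\zeta\otimes\bar\zeta+C_0(k+r)K,
\]
where $K$ is $r$-admissible and $C_0$ is an absolute constant.
\end{lem}
\begin{proof}
H\"older's inequality gives $|\bar F|\leq e\|F\|_r$ for any random
variable $F$. The bound on $\bar\zeta$ therefore follows from
\eqref{mom1}, with $Q=\bar\zeta$.

Put $J=\bar\Theta-\bar\zeta\otimes\bar\zeta$. Since
$|\br{\bar\zeta\otimes\bar\zeta,T}|\leq|\bar\zeta|^2\op{T}$, we deduce
from \eqref{mom2} that
\[
|\br{J,T}|\;\leq\;C(k+r)\big(\sqrt r\,\hs{T}+r\op{T}\big).
\]
By \eqref{theta}, $\br{Q,JQ}$ is the conditional variance of
$\br{Q,\zeta}$, minus $2k|Q|^2+4\br{Q^2,\bar\zeta}$. The variance is
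non-negative, and $|Q^2|\leq|Q|^2$, so
\[
\br{Q,JQ}\;\geq\;-(2k+4|\bar\zeta|)|Q|^2\;\geq\;-C(k+r)|Q|^2.
\]
It suffices to take $C_0$ larger than both these values of $C$.
\end{proof}

\begin{prop}\label{gaussrect}
Let $r\geq 3$, let $\chi$ be the indicator of an event of the form
$\{x\in E_1,\;G\in E_2\}$, and put $p=\bE\chi+e^{-r}$. Then
\[
|\bE\chi Z|\;\leq\;Cr^{3/2}(k+r)^{1/2}p\sands
\frac{(\bE\chi Z)^2}{p}\;\leq\;\bE\chi W+Cr^2(k+r)\,p\,.
\]
\end{prop}
\begin{proof}
We may assume that $\bE\chi>0$. Let $s$ be the larger of $r$ and
$-\log\bE\chi$, and let bars denote means conditional on the event.
Under this conditioning $x$ and $G$ remain independent, so
$\bar Z=\br{\bar\xi,\bar\zeta}$ and $\bar W=\br{\bar\Xi,\bar\Theta}$.

Apply Lemma \ref{onesided} to $G$, and its single column case to $x$,
with $s$ in place of $r$. This gives $|\bar\xi|^2\leq Cs^2$ and
$|\bar\zeta|^2\leq Cs(k+s)$, so that
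$|\bar Z|\leq Cs^{3/2}(k+s)^{1/2}$. It also gives $s$-admissible
operators $K_1$ and $K_2$ for which
\begin{align*}
\bar W\;=\;\bar Z^2&+C_0(k+s)\br{\bar\xi,K_2\bar\xi}
+C_0(1+s)\br{\bar\zeta,K_1\bar\zeta}\\
&+C_0^2(1+s)(k+s)\br{K_1,K_2}\,.
\end{align*}
The three final inner products are at least $-|\bar\xi|^2$,
$-|\bar\zeta|^2$ and $-5s$, the last by Lemma \ref{pairing}. Hence
\[
\bar Z^2\;\leq\;\bar W+Cs^2(k+s)\,.
\]

Multiply this inequality, and the bound on $|\bar Z|$, by $\bE\chi$. If
$s=r$, the claims follow because $\bE\chi\leq p$. Otherwise
$\bE\chi=e^{-s}$, and they follow because $s^2(k+s)e^{-s}$ and
$s^{3/2}(k+s)^{1/2}e^{-s}$ are decreasing for $s\geq 3$.
\end{proof}

\section{Hyperplane sections}\label{hyse}

The Gaussian model does not reach the singular measure $\lambda_0$. In
this section we supply the missing rung, by the method of
\cite{klre:qow}.

Two classical facts are required. Let $d\geq 3$, and let $\mathcal{R}$
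send a function on $S^{d-1}$ to its averages over the great spheres
$y^\perp$. Firstly, $\mathcal{R}$ annihilates spherical harmonics of odd
degree, and multiplies those of even degree $j$ by
\[
\rho_j\;=\;(-1)^{j/2}\prod_{i=1}^{j/2}\frac{2i-1}{d+2i-3}\,;
\]
see \cite[\S3.4]{gro:gaf}. So $|\rho_j|$ decreases with $j$, and
$|\rho_j|\leq(j/d)^{j/2}$ for $j\leq d$.

Secondly, any spherical harmonic $h$ of degree $j$ satisfies
\begin{equation}\label{hyper}
\|h\|_q\;\leq\;(q-1)^{j/2}\|h\|_2\qquad\text{for $q\geq 2$}.
\end{equation}
Indeed, its homogeneous extension lies in the $j$th Wiener chaos, where
this is Nelson's inequality \cite[Chapter 5]{jan:ghs}. Passing to the
sphere divides the two sides by the Gaussian $L^q$ and $L^2$ norms of
$|x|^j$, of which the former is the larger.

\begin{lem}\label{radon}
Let $r\geq 3$ and $d\geq e^2r^2$. If $f,g\colon S^{d-1}\to[0,1]$ have
means $a$ and $b$, then
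\[
|\br{\mathcal{R}f,g}-ab|\;\leq\;15\,(r^2\!/d)\,(ab+e^{-r})\,.
\]
\end{lem}
\begin{proof}
The left hand side is at most $\sum|\rho_j|\,\|f_j\|_2\|g_j\|_2$, where
$f_j$ and $g_j$ are the harmonic components, and the sum is over even
$j\geq 2$. Put $p=ab+e^{-r}$ and $\theta=e^2r^2/d\leq 1$.

For $j\leq r$, take $q=1+r/j$. Since $\|f_j\|_2^2=\br{f,f_j}$,
H\"older's inequality and \eqref{hyper} give
$\|f_j\|_2\leq(r/j)^{j/2}a^{1-1/q}$, and similarly for $g$. Also
$(ab)^{1-1/q}\leq p\,e^{r/q}\leq p\,e^j$. So the $j$th term is at most
$(\theta/j)^{j/2}p$, and these terms sum to at most $\theta p$.

The least even $j>r$ satisfies $j\leq 2r$. By the Cauchy--Schwarz
inequality, the remaining terms therefore sum to at most
\[
(2r/d)^{r/2}\;\leq\;e^{-r}\theta^{r/2}\;\leq\;\theta p\,.
\]
The result follows because $2e^2<15$.
\end{proof}

\begin{cor}\label{rung}
If $r\geq 3$ and $m\geq e^2r^2$, then every rectangle $R$ satisfies
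\[
|\lambda_k(R)-\lambda_{k+1}(R)|\;\leq\;
15\,(r^2\!/m)\big(\lambda_{k+1}(R)+e^{-r}\big)
\]
for $k=0$ and $1$.
\end{cor}
\begin{proof}
Put $d=m+k+1\leq n$. Choose a uniform unit vector $y$ in $\bR^d$, and
then a uniform $m$-plane $H$ in $y^\perp\subset\bR^d$. The overlap of
$H$ with a uniform unit vector of $\bR^d$ has law $\beta_{k+1}$, and its
overlap with a uniform unit vector of $y^\perp$ has law $\beta_k$.

Write $R=A\times B$. For fixed $U$ in $O(n)$, let $f(x)=1_A(Ux)$, and
let $g(y)$ be the probability, given $y$, that $UH$ lies in $B$. The
averages over $U$ of $ab$ and $\br{\mathcal{R}f,g}$ are then
$\lambda_{k+1}(R)$ and $\lambda_k(R)$. It remains to average the
inequality of Lemma \ref{radon}.
\end{proof}

\section{The recurrence}\label{re}

We now transfer Proposition \ref{gaussrect} to the ladder, and sum the
resulting recurrence from the middle to each end.

Given a rectangle $R$ and a real number $r\geq 3$, write
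\[
p_k\;=\;\lambda_k(R)+e^{-r}\sands D_k\;=\;p_{k+2}-p_k
\]
for every $k\geq 0$. As before, $N$ stands for $m+k$.

\begin{prop}\label{recur}
For any $1\leq k\leq m$,
\begin{align}
Nk\,|D_k|&\;\leq\;Cr^{3/2}(k+r)^{1/2}p_k\,,\label{first}\\
N^2k^2D_k^2/p_k&\;\leq\;
k(k+2)\big(w_{k+2}D_{k+2}-w_kD_k\big)+Cr^2(k+r)\,p_k\,.\label{second}
\end{align}
\end{prop}
\begin{proof}
For fixed $U$, Remark \ref{product} allows us to apply Proposition
\ref{gaussrect} to $\chi=1_R(U\hat x,UH_G)$. Average both of its
inequalities over $U$, using Jensen's inequality for the convex
functions $|z|$ and $z^2/p$ on the half plane $p>0$. By \eqref{model},
the average of $p$ is $p_k$. The averages of $\bE\chi Z$ and
$\bE\chi W$ are given by Corollary \ref{diffs}, with $\phi(t)=\nu_t(R)$.
\end{proof}

\begin{thm}\label{logconvex}
There are absolute constants $c_1,C_1>0$ such that, whenever
$3\leq r\leq c_1\sqrt n$, every rectangle $R$ satisfies
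\[
\big(\nu_1(R)+e^{-r}\big)\big(\nu_0(R)+e^{-r}\big)\;\geq\;
e^{-C_1r^2/n}\big(\nu(R)+e^{-r}\big)^2.
\]
\end{thm}
\begin{proof}
Put $\delta_k=D_k/p_k$ and $v_k=w_k\delta_k$. By \eqref{first},
\begin{equation}\label{delta}
N^2\delta_k^2\;\leq\;Cr^3(k+r)/k^2
\end{equation}
for $1\leq k\leq m$, so $|\delta_k|\leq Cr^2/m$. Choose $c_1$ so small
that $|\delta_k|\leq 1/2$ and $30r^2\leq m$.

Divide \eqref{second} by $k(k+2)p_k$, noting that
$D_{k+2}/p_k=(1+\delta_k)\delta_{k+2}$. The result is
\[
(1+\delta_k)\,v_{k+2}\;\geq\;
v_k+\frac{k}{k+2}\,N^2\delta_k^2-\frac{Cr^2(k+r)}{k^2}\,.
\]
On the other hand, $w_k\leq N^2$ gives
$(1+\delta_k)v_k\leq v_k+N^2\delta_k^2$. On subtraction the leading
quadratic terms cancel, and leave
\[
(1+\delta_k)(v_{k+2}-v_k)\;\geq\;
-\frac{2N^2\delta_k^2}{k}-\frac{Cr^2(k+r)}{k^2}\,.
\]
By \eqref{delta}, we conclude that
\begin{equation}\label{mono}
v_k\;\leq\;v_{k+2}+e_k,\qquad\text{where}\quad
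e_k\;=\;Cr^2(k+r)^2/k^3.
\end{equation}

Let $k_0$ be whichever of $1$ and $2$ has the same parity as $m$. In the
following sums, the indices range over $k_0$, $k_0+2$, \dots, $m-2$. Put
$\kappa=\sum_k1/w_k$, which depends only on $m$. Iteration of
\eqref{mono} gives $v_k\leq v_m+\sum_{j\geq k}e_j$, and
$w_k\geq m^2/2$. So
\[
\log\frac{p_m}{p_{k_0}}\;=\;\sum_k\log(1+\delta_k)\;\leq\;
\sum_k\frac{v_k}{w_k}\;\leq\;\kappa v_m+\frac{2}{m^2}\sum_jj\,e_j\,.
\]
Moreover $\sum_jje_j\leq Cr^2\sum_j(1+r^2/j^2)\leq Cr^2m$, because
$r^2\leq m$. Corollary \ref{rung} gives
$p_k\geq e^{-30r^2/m}p_{k+1}$ for $k=0$ and $1$. Altogether,
\begin{equation}\label{half}
\log(p_m/p_0)\;\leq\;\kappa v_m+Cr^2\!/m\,.
\end{equation}

Now apply \eqref{half} to the mirror image $R'$. By \eqref{mirror}, this
leaves $p_m=\nu(R)+e^{-r}$ unchanged, and reverses the sign of $v_m$. It
replaces $p_0=\nu_1(R)+e^{-r}$ by $\nu_0(R)+e^{-r}$. Adding the two
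inequalities eliminates $\kappa v_m$, and proves the theorem.
\end{proof}

\begin{rem}
The term $\kappa v_m$ is only bounded by $Cr^{3/2}/\sqrt n$. Discarding
it therefore requires $r$ to be at most of order $n^{1/3}$, which is the
range of \cite{klre:qow}. The gain comes from cancelling it against its
mirror image.
\end{rem}

\section{Sampling}\label{sa}

Theorem \ref{logconvex} concerns averages over sets of subspaces. This
section converts it into a statement about individual subspaces, by
choosing a set on which $\sigma_H(A)$ is almost constant.

\begin{proof}[Proof of Theorem \ref{sampling}]
Take $c\leq c_1/7$, and small enough for the hypothesis on $s$ to force
$s\geq 1$. Define
\[
a(H)\;=\;\frac{\sigma_H(A)}{\sigma(A)}+e^{-2s}\sands
b(H)\;=\;a(H^\perp)\,.
\]
Put $r=7s$ and $\theta=\exp(-(C_1r^2+1)/n)$, and suppose that the set on
which $ab<\theta$ has measure greater than $e^{-s}$.

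The values of $\log a$ lie in $[-2s,s+1]$. Since $n\leq e^s$, this
interval is covered by at most $(3s+2)n\leq e^{3s}$ intervals of length
$1/n$. So there exist $a_0>0$ and a set $B$ with $\mu(B)\geq e^{-4s}$,
on which
\[
a_0\;\leq\;a\;\leq\;e^{1/n}a_0\sands b\;<\;\theta/a_0\,.
\]
The rectangle $R=A\times B$ has $\nu(R)\geq e^{-5s}$, so
$e^{-r}\leq e^{-2s}\nu(R)$. By \eqref{ends},
\[
\nu_1(R)+e^{-r}\;\leq\;e^{1/n}a_0\,\nu(R)\sands
\nu_0(R)+e^{-r}\;<\;(\theta/a_0)\,\nu(R)\,.
\]
The product of these inequalities contradicts Theorem \ref{logconvex}.

Hence $ab\geq\theta\geq 1-Cs^2/n$ with probability at least $1-e^{-s}$.
The ratios $\sigma_H(A)/\sigma(A)$ are at most $e^s$, so removing the
summands $e^{-2s}$ reduces $ab$ by at most $3e^{-s}\leq 3/n$.
\end{proof}

\section{Communication}\label{co}

It remains to apply the preceding estimates to protocols, and to compare
the outcome with the upper bound.

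Once its coins are fixed, a protocol of cost $L$ partitions the inputs
into at most $2^L$ rectangles, on each of which the answer is constant
\cite[Chapter 1]{kuni:cc}. This includes the inputs that violate the
promise, on which it may be made to stop after $L$ bits. No other
property of protocols is needed for the lower bound.

\begin{prop}\label{tv}
Suppose that $S^{n-1}\times Gr$ is partitioned into at most $2^L$
rectangles $R$, and put $r=L+3$. Then
\begin{equation}\label{tvend}
\sum_R|\nu_1(R)-\nu_0(R)|\;\leq\;Cr/\sqrt n\,,
\end{equation}
and for any $1\leq k\leq m$,
\begin{equation}\label{tvstep}
\sum_R|\lambda_{k+2}(R)-\lambda_k(R)|\;\leq\;
\frac{Cr\sqrt{k+r}}{(m+k)\,k}\,.
\end{equation}
\end{prop}
\begin{proof}
For every probability measure $\lambda$, the numbers $\lambda(R)+e^{-r}$
have the same sum $\tau$, and $\tau\leq 2$.

Inequality \eqref{tvend} is trivial if $r>c_1\sqrt n$. Otherwise, put
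$a_R=\nu_1(R)+e^{-r}$ and $b_R=\nu_0(R)+e^{-r}$. Theorem \ref{logconvex}
gives $\sum_R\sqrt{a_Rb_R}\geq(1-C_1r^2\!/2n)\,\tau$, and so
\[
\sum_R\big(\sqrt{a_R}-\sqrt{b_R}\,\big)^2\;\leq\;2C_1r^2\!/n\,.
\]
Since $\sum_R(\sqrt{a_R}+\sqrt{b_R}\,)^2\leq 8$, the Cauchy--Schwarz
inequality yields \eqref{tvend}.

For \eqref{tvstep}, sum \eqref{second} over $R$. The differences $D_k$
and $D_{k+2}$ each sum to zero, so
$\sum_RD_k^2/p_k\leq Cr^2(k+r)/(Nk)^2$. Now use the Cauchy--Schwarz
inequality again, with $\sum_Rp_k\leq 2$.
\end{proof}

The matching upper bound is Raz's protocol
\cite{raz:esq,klre:qow,gosm:ccd}. We include a proof of the form that we
require, in which $n$ is arbitrary.

\begin{lem}\label{raz}
Let $\ell$ and $m$ be positive integers. Suppose that Alice has a unit
vector $x$ in $\bR^n$, and Bob a symmetric matrix $0\leq M\leq I$ with
$\tr M\leq m$. Using public coins and one message of $6\ell+1$ bits, Bob
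can estimate $x^\top Mx$ with mean square error at most
$10(m+\ell)/\ell^2$.
\end{lem}
\begin{proof}
The coins provide $2^{6\ell}$ independent standard Gaussian vectors.
Alice names the first such $g$ for which $\alpha=\br{g,x}$ lies in
$[\sqrt\ell,\sqrt{\ell+1}\,]$, and Bob's estimate is
$(g^\top Mg-\tr M)/\ell$. Each vector qualifies with probability at
least $e^{-3\ell}$. So none does with probability at most
$\exp(-e^\ell)\leq\ell^{-2}$; in that case Alice reports failure, and
Bob's estimate is $0$.

Given $\alpha$, the vector $g-\alpha x$ is standard Gaussian in
$x^\perp$. Hence $g^\top Mg-\tr M$ has conditional mean
$(\alpha^2-1)x^\top Mx$, which lies within $1$ of $\ell x^\top Mx$. Its
conditional variance is at most
$2\tr M^2+4\alpha^2\leq 2m+4\ell+4$. The mean square error is therefore
at most $(2m+4\ell+6)/\ell^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For the upper bound, regard $\bK^n$ as a real vector space, so that $H$
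has dimension at most $4m$. Apply Lemma \ref{raz} to $M=P_H$, with
$\ell=\lceil100\sqrt m/\ep\rceil$. Since $\ep\sqrt m\geq 1/2$,
Chebyshev's inequality shows that Bob's estimate of $t$ is in error by
$\ep$ or more with probability less than $1/3$. He compares it with
$1/2$, and announces the result.

For the lower bound, the inclusion $\bR^{2m}\subset\bK^n$ and extension
of scalars preserve overlaps. So we may assume that $\bK=\bR$ and
$n=2m$. The cost $L$ is at least $1$, so $r=L+3\leq 4L$. Also
$\sqrt m/\ep\leq 2m$, so we may assume that $m\geq 4000$. Say that the
protocol \emph{accepts} when it declares that $t\geq 1/2+\ep$. The
bounds of Proposition \ref{tv} hold for each value of the coins, and
therefore control differences between acceptance probabilities.

These probabilities differ by at least $1/3$ under $\nu_1$ and $\nu_0$.
So \eqref{tvend} gives $r\geq c\sqrt m$, which proves the theorem for
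$\ep\geq 1/20$.

Next suppose that $\sqrt{10/m}\leq\ep\leq 1/20$. Choose $k\equiv m$ mod
$2$ such that
\[
8\ep m\;\leq\;m-k\;<\;8\ep m+2\,;
\]
then $k\geq m/2$ and $m-k\leq 9\ep m$. The measure $\beta_k$ has mean
$m/(m+k)\geq 1/2+2\ep$, and variance at most $1/(2m)$. By Chebyshev's
inequality, it gives mass at least $19/20$ to $[1/2+\ep,1]$. So the
acceptance probabilities under $\lambda_k$ and its mirror image differ
by at least $1/4$. Both measures are joined to $\lambda_m$ by $(m-k)/2$
steps of the ladder. Applying \eqref{tvstep} to the partition and to its
mirror image gives
\[
\frac14\;\leq\;C\ep m\cdot\frac{r\sqrt{m+r}}{m^2}\,.
\]
If $r\leq m$, this shows that $r\geq c\sqrt m/\ep$. If $r>m$, the same
conclusion holds because $m\geq\sqrt m/\ep$.

Finally, a protocol for $\ep<\sqrt{10/m}$ also solves the problem for
$\sqrt{10/m}$. So $r\geq cm\geq c\sqrt m/(2\ep)$, as required.
\end{proof}

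To conclude, let $F$ be a partial Boolean function on a product of two
finite sets. A \emph{one-way protocol with $q$ qubits} for $F$ assigns a
density matrix $\varrho_a$ on $\bC^{2^q}$ to each input $a$ of Alice,
and an operator $0\leq M_b\leq I$ to each input $b$ of Bob. It is
required that $\tr\varrho_aM_b\geq 2/3$ when $F(a,b)=1$, and that
$\tr\varrho_aM_b\leq 1/3$ when $F(a,b)=0$.

\begin{cor}\label{qubits}
Among all $F$ that admit a one-way protocol with $q\geq 1$ qubits, the
largest two-way randomised communication cost is $\Theta(2^{q/2})$.
\end{cor}
\begin{proof}
For the upper bound, Alice draws $j$ independent unit eigenvectors of
$\varrho_a$, with probabilities given by the eigenvalues. The players
apply Lemma \ref{raz} to each, over $\bR$ and with $m=2^{q+1}$. The
average of Bob's estimates differs from $\tr\varrho_aM_b$ by at most
$j^{-1/2}+(10(m+\ell))^{1/2}/\ell$ in $L^2$. This is less than $1/12$
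when $j$ is a large constant and $\ell$ a large multiple of $\sqrt m$,
and Chebyshev's inequality applies.

For the lower bound, put $n=2^q$. Choose finite $1/10$-nets in $S^{n-1}$
and $Gr$, measuring distance in the latter by the operator norm of
projections. On their product, let $F$ be $1$ when $t\geq 2/3$, and $0$
when $t\leq 1/3$. Sending $x$ and measuring $P_H$ is a one-way protocol
with $q$ qubits. Rounding an arbitrary pair $(x,H)$ to the nets is a
Borel operation, and changes its overlap by at most $3/10$. So every
classical protocol for $F$ solves the vector in subspace problem, and
Theorem \ref{main} applies.
\end{proof}

\setcounter{equation}{0}
\renewcommand{\theequation}{A.\arabic{equation}}

\section*{Appendix A}

The first table records special cases of the main theorem. The second
provides a check on the identities of \S\ref{wimo}.

\begin{exa}
By Theorem \ref{main}, the order of $\cc_\bK(n,m,\ep)$ is as follows,
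for each of $\bR$, $\bC$ and $\bH$.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{|c||c|c|c|c|c|}
\hline
m&1&\lfloor\sqrt n\rfloor&n/2&n/2&n/2\\
\hline
\ep&1/2&1/2&1/2&n^{-1/4}&n^{-1/2}\\
\hline
\text{order}&1&n^{1/4}&n^{1/2}&n^{3/4}&n\\
\hline
\end{array}
\]
\end{exa}

\begin{exa}
By Corollary \ref{diffs}, the two simplest choices of $\phi$ give the
following values, where $N=m+k$.
\[
\renewcommand{\arraystretch}{2.1}
\begin{array}{|c||c|c|c|c|}
\hline
\phi&\int\phi\,d\beta_k&D_k&\bE[\phi Z]&\bE[\phi W]\\
\hline
1&1&0&0&0\\
\hline
1-t&\dfrac kN&\dfrac{2m}{N(N+2)}&\dfrac{2mk}{N+2}&
\dfrac{16mk(k+2)}{(N+2)(N+4)}\\[.6em]
\hline
\end{array}
\]
\end{exa}

\end{document}
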